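\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\title{On the $K$-trivial extremal rays of rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\NE}{\overline{NE}}
\newcommand{\RE}{\overline{RE}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\maketitle

\begin{abstract}
We extend the cone theorem to the hyperplane $K_X+\Delta=0$ for rationally connected klt pairs of any dimension: every extremal ray in this hyperplane is a limit of rays spanned by rational curves. When $-(K_X+\Delta)$ is nef, Kleiman's criterion therefore holds with rational curves alone. This gives a numerical criterion for $\mathbb{Q}$-Fano varieties.
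\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

\indent

Varieties are complex and projective unless another ground field is named.

Our subject is the question of which curves one has to examine in order to decide that a divisor, and especially the anticanonical divisor, is ample. The general answer is due to Kleiman.

\begin{thm}\textbf{\textup{\cite{Kleiman}}}\label{Kleiman}
An $\mathbb{R}$-Cartier divisor on a projective variety $X$ is ample exactly when it is positive on $\NE(X)\setminus\{0\}$.
\end{thm}

We compare $\NE(X)$ with a smaller cone.

\begin{defn}
Let $\RE(X)\subset\NE(X)$ be the closed convex cone spanned by the classes of rational curves. Fix an ample divisor $H$. An $\mathbb{R}$-Cartier divisor $D$ is \textit{rationally ample} if there is an $\varepsilon>0$ such that $D\cdot R\ge\varepsilon H\cdot R$ for all rational curves $R$. Equivalently, $D$ is positive on $\RE(X)\setminus\{0\}$.
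\end{defn}

The test in Theorem \ref{Kleiman} can be weakened in two ways. One may forget the limit classes, which leads to strictly nef divisors. Or one may forget the curves of positive genus, which leads to rationally ample divisors. Neither condition implies ampleness in general (see Mumford's example in \cite{Ha70}, and Remark \ref{sharp}), but one expects the failure to come from positivity of $K_X$.

In the first direction, Campana and Peternell \cite{CP} asked whether a strictly nef anticanonical divisor is ample. This was proved for smooth 3-folds by Serrano \cite{Serrano} and for canonical 3-folds by Uehara \cite{Uehara}; see \cite{Liu} for 4-folds. Manifolds with strictly nef $-K_X$ are rationally connected \cite{LOY}. Serrano also conjectured that $K_X+tD$ is ample for a strictly nef Cartier divisor $D$ and $t\gg0$. For pseudo-effective $K_X$ this follows from the generalised abundance theorem announced in \cite{OpenAI}.

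In the second direction there are the following results.

\begin{thm}\label{known}
Let $(X,\Delta)$ be a projective klt pair.
\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{enumerate}
\item \textup{(\cite{Mori82}; \cite{KM}, Theorem 3.7)} Every extremal ray of $\NE(X)$ on which $K_X+\Delta$ is negative is spanned by a rational curve.
\item \textup{\cite{TZ}} If $X$ is smooth and rationally connected, every curve is algebraically equivalent to a $\mathbb{Z}$-linear combination of rational curves.
\end{enumerate}
\end{thm}

Statement (ii) does not control the signs of the coefficients. Statement (i) is silent on the hyperplane $K_X+\Delta=0$, and this is just where a nef anticanonical divisor fails to be ample. There the cone can be round and its extremal rays irrational. For surfaces this part of the cone can be studied by the Riemann--Roch theorem, as in \cite{Kovacs} and \cite{Totaro}. We treat all dimensions. \\

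\noindent
\textbf{Main Theorem (=Theorem \ref{main}).} {\itshape Let $(X,\Delta)$ be a projective klt pair with $X$ rationally connected. Then every extremal ray of $\NE(X)$ on which $K_X+\Delta\le0$ is a limit of rays spanned by rational curves. In particular, if $-(K_X+\Delta)$ is nef, then $\NE(X)=\RE(X)$.} \\

The first assertion needs no global positivity of $-(K_X+\Delta)$. The second applies, for instance, to all rationally connected klt Calabi--Yau pairs. We obtain the following analogues, for rational curves, of the statements of Serrano and Campana--Peternell (Corollaries \ref{adjoint} and \ref{Fano}).

\begin{itemize}
\item If $D$ is a nef and rationally ample $\mathbb{R}$-divisor on a rationally connected klt pair, then $K_X+\Delta+tD$ is ample for $t\gg0$.
\item A klt variety with nef $-K_X$ is $\mathbb{Q}$-Fano if and only if it is rationally connected and $-K_X$ is rationally ample.
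\end{itemize}

Rational ampleness involves fewer curves than strict nefness but asks for a uniform bound, so we do not claim the strictly nef conjectures themselves. The Main Theorem also holds when the base of the maximal rationally connected fibration is of general type (Theorem \ref{MRC}).

Mori's argument pulls back a curve by Frobenius and breaks the map while keeping its source fixed. This produces nothing when the canonical degree is zero. We break the source instead. In \S 1 we take a curve on which the tangent bundle is almost nef and pull it back by Frobenius. Comparatively few rational curves then suffice to make the map unobstructed, so that it lifts to characteristic zero and follows its source to a totally degenerate curve. In \S 2 we show that a ray violating the Main Theorem would be a limit of curves on which the tangent bundle is almost nef. The two results are combined in \S 3.

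Several ideas are borrowed. Killing obstructions by attaching rational curves is due to Graber, Harris and Starr \cite{GHS}, and degenerating the resulting curve to rational ones is the strategy of \cite{TZ}. For the use of positive characteristic to construct free curves of higher genus, compare Jovanovic, Lehmann and Riedl \cite{JLR}. The variational argument in Lemma \ref{ci} is the Zariski decomposition for curves of Lehmann and Xiao \cite{LX}. The main point here is the error bound in Proposition \ref{approx}, which is independent of the genus and degree of the curve. \\

\noindent
\textit{Notation and Convention.}

\noindent
(i) In a pair $(X,\Delta)$, the variety $X$ is normal, $\Delta$ is an effective $\mathbb{Q}$-divisor, and $K_X+\Delta$ is $\mathbb{Q}$-Cartier. We do not assume $\mathbb{Q}$-factoriality. A $\mathbb{Q}$-Fano variety is a klt variety with ample $-K_X$.

\noindent
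(ii) ``Extremal ray'' is meant in the sense of convex geometry, with no condition on the sign of $K_X$. Rational curves may be singular.

\noindent
(iii) $T_X$ is the dual of $\Omega^1_X$. The largest and smallest slopes in a Harder--Narasimhan filtration are denoted by $\mu_{\max}$ and $\mu_{\min}$. \\

For the deformation theory of curves we refer to \cite{Kollar}, and for singularities of pairs to \cite{KM}.

\section{Proof of the approximation by rational curves}

\indent

We use the following fact twice (\cite{Kollar}, II.1.7). Let $\mathcal{C}\to S$ be a flat projective family of reduced curves and $\mathcal{Y}\to S$ a smooth projective morphism. Then the maps $h$ with $H^1(h^*T_{\mathcal{Y}/S})=0$ form an open subscheme of $\Hom_S(\mathcal{C},\mathcal{Y})$ which is smooth over $S$.

\begin{lem}\label{degenerate}
Let $h:C\to Y$ be a morphism from a smooth projective curve to a smooth projective variety. If $H^1(C,h^*T_Y)=0$, then $h_*[C]\in\RE(Y)$.
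\end{lem}

\begin{proof}
There is a projective family of nodal curves $\mathcal{C}\to B$ over a smooth connected quasi-projective curve such that one fiber is $C$ and some fiber $\mathcal{C}_{b}$ has only rational components. In genus at least two this follows from the irreducibility of the Hilbert scheme of tricanonical stable curves \cite{DM}. In genus one use a pencil of plane cubics, and in genus zero a constant family.

The scheme $\Hom_B(\mathcal{C},Y\times B)$ is smooth over $B$ at $[h]$, so the component through $[h]$ dominates $B$. After a finite surjective base change we get a rational map $\mathcal{C}\dashrightarrow Y$ which sends the general fiber to a cycle of class $h_*[C]$. The surface $\mathcal{C}$ has only $A_k$-singularities. Resolving them, and then the indeterminacy of the map, introduces only rational curves. Hence the fiber over a point above $b$ is an effective sum of rational curves. Its push-forward to $Y$ has class $h_*[C]$.
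\end{proof}

The next lemma is the comb construction of \cite{GHS}, with a count of the teeth.

\begin{lem}\label{comb}
Over an algebraically closed field of any characteristic, let $f:C\to Y$ be a morphism from a smooth projective curve of genus $g$ to a smooth projective variety. Let $V$ be a set of smooth free rational curves in $Y$. Assume that, for all but finitely many $t\in C$, the tangent lines of the members of $V$ through $f(t)$ span $T_{f(t)}Y$. Let $D$ be a divisor of degree $g+1$ on $C$.

Then there are $R_1,\dots,R_m\in V$ and a morphism $h:C\to Y$ such that
\[ m\le h^1(C,f^*T_Y(-D)),\qquad H^1(C,h^*T_Y)=0,\qquad h_*[C]\equiv f_*[C]+\sum_{i=1}^m R_i. \]
\end{lem}

\begin{proof}
We build vector bundles $f^*T_Y=E_0\subset E_1\subset\cdots$, where $E_i$ agrees with $E_0$ away from distinct points $t_1,\dots,t_i$. Suppose that $H^1(E_i(-D))\ne0$. By Serre duality there is a nonzero map $\varphi:E_i\to\omega_C(D)$. Choose a general point $t_{i+1}$, and a curve $R_{i+1}\in V$ through $f(t_{i+1})$ whose tangent line $\ell$ is not killed by $\varphi$. Let $E_{i+1}$ be the sheaf of rational sections of $E_i$ with at most a simple pole at $t_{i+1}$ in the direction $\ell$. Then $\varphi$ does not extend to $E_{i+1}$, so
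\[ h^1(E_{i+1}(-D))<h^1(E_i(-D)). \]
Thus $H^1(E_m(-D))=0$ for some $m\le h^1(E_0(-D))$. For every $x\in C$ the divisor $D-x$ has degree $g$, so it is linearly equivalent to an effective divisor, and $H^1(E_m(-x))=0$. Therefore $E_m$ is globally generated and $H^1(E_m)=0$.

Let $\Gamma\subset C\times Y$ be the graph of $f$. Put $R_i'=\{t_i\}\times R_i$, and let $N$ be the normal bundle of the connected nodal curve $Z=\Gamma\cup R_1'\cup\dots\cup R_m'$. The restriction of $N$ to a component is obtained from the normal bundle of that component by allowing a simple pole at each node, in the direction of the other branch. This is the local computation of \cite{GHS}, Lemma 2.6, and it is valid in any characteristic. Hence $N|_\Gamma=E_m$, and $N|_{R_i'}$ is a sum of line bundles of nonnegative degree. The sequence
\[ 0\to\bigoplus_i N|_{R_i'}(-1)\to N\to E_m\to0 \]
shows that $H^1(N)=0$ and that global sections generate $N$ at every node.

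So the Hilbert scheme is smooth at $[Z]$, and a general deformation $Z'$ of $Z$ smooths all the nodes. The curve $Z'$ is smooth, connected and of degree one over $C$, so it is the graph of a morphism $h$ with the stated class. Its normal bundle is $h^*T_Y$, and $H^1(h^*T_Y)=0$ by semicontinuity.
\end{proof}

The number $m$ in Lemma \ref{comb} includes a contribution from the genus, which can be far larger than the degree of the curve. Frobenius makes this contribution negligible, and we get the main result of this section.

\begin{prop}\label{approx}
Let $Y$ be a smooth projective rationally connected variety of positive dimension, and fix a norm on $N_1(Y)$. There are a dense open set $U\subset Y$ and a constant $c$ with the following property. Let $f:C\to Y$ be a morphism from a smooth projective curve whose image meets $U$, and let $a$ be a positive integer with $\mu_{\min}(f^*T_Y)>-a$. Then
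\[ \mathrm{dist}\bigl(f_*[C],\,\RE(Y)\bigr)\le ca. \]
\end{prop}

\begin{proof}
The statement for $Y\times\PP^2$ implies the statement for $Y$: apply it to the product of $f$ and a suitable constant map, and project. So we may assume that $n=\dim Y\ge3$. Then there is a closed embedding $u_0:\PP^1\to Y$ with $u_0^*T_Y$ ample (\cite{Kollar}, IV.3.7 and II.3.14).

Choose line bundles $L_1,\dots,L_\rho$ forming a basis of $N^1(Y)$. We may take the norm to be $\|z\|=\max_i|L_i\cdot z|$. Put $d=\|u_{0*}[\PP^1]\|$. Let $V\subset\Hom(\PP^1,Y)$ be the open subscheme of closed embeddings $u$ such that $u^*T_Y$ is ample and $|\deg u^*L_i|\le d$ for all $i$. Since $H^1(u^*T_Y(-2))=0$, taking the derivative at $0\in\PP^1$ gives a smooth morphism from $V$ to the total space of $T_Y$ (\cite{Kollar}, II.3.5). Thus $U=\{u(0)\mid u\in V\}$ is open and nonempty, and at every point of $U$ the tangent lines of members of $V$ span the tangent space. We show that this $U$ and $c=nd$ have the required property. \\

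\underline{Step 1: reduction to a finite field.}

Let $g$ be the genus of $C$ and pick $x\in C$. The bundle $G=f^*T_Y(ax)$ has positive minimal slope, so it is ample \cite{Ha71}. Spread out $Y$, $C$, $f$, $x$ and the $L_i$ over $S=\mathrm{Spec}\,A$, where $A\subset\mathbb{C}$ is a finitely generated ring. We get smooth projective families $\mathcal{Y}$ and $\mathcal{C}$ with geometrically connected fibers.

The conditions defining $V$ define an open subscheme of $\Hom_S(\PP^1_S,\mathcal{Y})$, again smooth over the total space of $T_{\mathcal{Y}/S}$. This gives an open set $\mathcal{U}\subset\mathcal{Y}$ extending $U$, with the same spanning property on every geometric fiber. After shrinking $S$, every fiber of $\mathcal{C}$ meets $f^{-1}(\mathcal{U})$, and $G$ is ample on every fiber. Fix a closed point $s\in S$, and let $k$ be an algebraic closure of its finite residue field $\kappa(s)$. \\

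\underline{Step 2: an unobstructed map over $k$.}

Let $q$ be a power of $\#\kappa(s)$, and let $F_q:C_k\to C_k$ be the $k$-linear Frobenius endomorphism of degree $q$. Since $G_k$ is ample, there is an $\eta>0$ such that the tautological class of $\PP(G_k)$ minus $\eta$ times a fiber is nef. Hence every quotient line bundle of $F_q^*G_k$ has degree at least $q\eta$.

Take $q$ with $q\eta>3g-1$, and a divisor $D$ of degree $g+1$ on $C_k$. Then $\Hom(F_q^*G_k,\omega_{C_k}(D))=0$, that is, $H^1(F_q^*G_k(-D))=0$. The bundle $(f_k\circ F_q)^*T_{Y_k}$ is a subsheaf of $F_q^*G_k$ of colength $naq$, so
\[ h^1\bigl((f_k\circ F_q)^*T_{Y_k}(-D)\bigr)\le naq. \]
Lemma \ref{comb}, applied to $f_k\circ F_q$, gives $h:C_k\to Y_k$ with $H^1(h^*T_{Y_k})=0$ and
\begin{equation}\label{degrees}
|\deg h^*L_i-q\deg f^*L_i|\le naqd\qquad(1\le i\le\rho).
\end{equation}

\underline{Step 3: return to characteristic zero.}

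Consider the open subscheme of $\Hom_S(\mathcal{C},\mathcal{Y})$ consisting of the maps which satisfy (\ref{degrees}) and $H^1(h^*T_{\mathcal{Y}/S})=0$. It is smooth over $S$, and nonempty by Step 2. So it dominates $S$, and its base change by $A\subset\mathbb{C}$ is nonempty. We obtain a complex morphism $h:C\to Y$ with the same two properties. By Lemma \ref{degenerate}, $\frac1q h_*[C]\in\RE(Y)$. By (\ref{degrees}), the distance from this class to $f_*[C]$ is at most $nda$.
\end{proof}

\section{Proof that the tangent sheaf is almost nef}

\indent

In this section $X$ is a normal projective variety of dimension $n\ge2$, not necessarily rationally connected. We fix an ample Cartier divisor $H$ and a class $z$ spanning an extremal ray of $\NE(X)$, normalized by $H\cdot z=1$. For an ample Cartier divisor $A$ we put
\[ z_A=\frac{A^{n-1}}{H\cdot A^{n-1}}. \]
This cycle can also be intersected with Weil divisors. We write $\mu^A_{\max}$ and $\mu^A_{\min}$ for the extreme slopes of $T_X$ with respect to $z_A$.

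\begin{lem}\label{ci}
Assume that $E\cdot z\ge0$ for every effective Cartier divisor $E$. Then there are ample Cartier divisors $A_j$ with $z_{A_j}\to z$.
\end{lem}

\begin{proof}
Fix $w$ in the interior of $\NE(X)$ and put $\gamma=z+\varepsilon w$ with $\varepsilon>0$. The set of nef classes $B\in N^1(X)$ with $B\cdot\gamma=1$ is compact and contains an ample class. Let $B$ maximize $B^n$ on this set, so that $B^n>0$. Put
\[ \beta_\varepsilon=B^{n-1}/B^n\in\NE(X). \]
For every nef $M$ and $t\ge0$, maximality gives $(B+tM)^n\le B^n(1+tM\cdot\gamma)^n$. Differentiating at $t=0$, we get $M\cdot\beta_\varepsilon\le M\cdot\gamma$. By duality,
\begin{equation}\label{dominate}
z+\varepsilon w-\beta_\varepsilon\in\NE(X).
\end{equation}

Next we bound $\beta_\varepsilon$ from below. By Siu's inequality (\cite{Laz}, Theorem 2.2.15, extended to real classes by continuity of the volume), $B-sH$ is big whenever $0<s<1/(nH\cdot\beta_\varepsilon)$. Big classes are nonnegative on $z$ by assumption. So for all such $s$ we have $s\le B\cdot z\le B\cdot\gamma=1$. Therefore $H\cdot\beta_\varepsilon\ge1/n$.

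By (\ref{dominate}) the classes $\beta_\varepsilon$ stay bounded as $\varepsilon\to0$. A subsequence converges to a nonzero class $\beta\in\NE(X)$ with $z-\beta\in\NE(X)$. Since $z$ is extremal, $\beta$ is a positive multiple of $z$. It remains to approximate each $B$ by an ample rational class.
\end{proof}

We need Miyaoka's bend-and-break along a foliation. Applied to the maximal destabilizing subsheaf $\mathcal{F}\subset T_X$, for which $c_1(\mathcal{F})\cdot z_A=(\mathrm{rank}\,\mathcal{F})\,\mu^A_{\max}$, it gives the following statement.

\begin{thm}\textup{(\cite{Miyaoka}; see also \cite{SB}, Theorem 9.0.2, and \cite{BM})}\label{BB}
Let $A$ and $M$ be ample Cartier divisors on $X$, and assume that $\mu^A_{\max}>0$. Then there is a rational curve $R\subset X$ with
\[ M\cdot R\le 2n\,\frac{M\cdot z_A}{\mu^A_{\max}}. \]
\end{thm}

\begin{lem}\label{mumax}
Assume that $z\notin\RE(X)$ and $z_{A_j}\to z$. Then $\limsup\mu^{A_j}_{\max}\le0$.
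\end{lem}

\begin{proof}
If $X$ has no rational curves, this is immediate from Theorem \ref{BB}. Otherwise consider the nonempty convex set
\[ \mathcal{K}=\{r\in\RE(X)\mid H\cdot r\ge1\}+\NE(X). \]
It contains the class of every rational curve. It is closed, because $H$ is a proper nonnegative function on $\NE(X)$.

Fix $t>0$. Since $z$ is extremal and not in $\RE(X)$, we have $tz\notin\mathcal{K}$. So there is an $M\in N^1(X)$ with
\[ tM\cdot z<\inf_{y\in\mathcal{K}}M\cdot y. \]
The class $M$ is nef, since it is bounded below on $\mathcal{K}$. Adding a small ample class preserves the inequality, so after scaling we may take $M$ to be an ample Cartier divisor. For large $j$, every rational curve $R$ then satisfies $M\cdot R>tM\cdot z_{A_j}$. By Theorem \ref{BB}, $\mu^{A_j}_{\max}<2n/t$ for these $j$. As $t$ is arbitrary, the lemma follows.
\end{proof}

\begin{prop}\label{almostnef}
Assume that $(X,\Delta)$ is klt, $(K_X+\Delta)\cdot z\le0$ and $z\notin\RE(X)$. Let $\pi:Y\to X$ be a projective resolution and $U\subset Y$ a dense open set. Then there are smooth curves $C_j\subset Y$, meeting $U$ and moving in covering families, such that with $d_j=H\cdot\pi_*C_j$ we have
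\[ d_j\to\infty,\qquad \frac{\pi_*[C_j]}{d_j}\to z,\qquad \liminf\frac{\mu_{\min}(T_Y|_{C_j})}{d_j}\ge0. \]
\end{prop}

\begin{proof}
Suppose that $E\cdot z<0$ for an effective Cartier divisor $E$. For small rational $\varepsilon>0$ the pair $(X,\Delta+\varepsilon E)$ is klt, and $(K_X+\Delta+\varepsilon E)\cdot z<0$. Then $z\in\RE(X)$ by Theorem \ref{known} (i), contrary to assumption. So Lemma \ref{ci} applies and gives $z_{A_j}\to z$.

Summing the slopes in the Harder--Narasimhan filtration of $T_X$, and using $\Delta\ge0$, we find
\[ \mu^{A_j}_{\min}+(n-1)\mu^{A_j}_{\max}\ \ge\ -K_X\cdot z_{A_j}\ \ge\ -(K_X+\Delta)\cdot z_{A_j}. \]
The right side has a nonnegative limit. By Lemma \ref{mumax}, $\liminf\mu^{A_j}_{\min}\ge0$.

Let $C_j$ be a general complete intersection of $n-1$ members of $|m_jA_j|$, with $m_j\ge j$ sufficiently large. It is smooth and meets $\pi(U)$. It lies in the open set over which $\pi$ is an isomorphism, since the complement of that set has codimension at least two. We may therefore regard it as a curve in $Y$. By the restriction theorem \cite{Flenner}, the Harder--Narasimhan filtration of $T_X$ restricts to that of $T_X|_{C_j}=T_Y|_{C_j}$. Hence $\mu_{\min}(T_Y|_{C_j})=d_j\,\mu^{A_j}_{\min}$, while $\pi_*[C_j]=d_j\,z_{A_j}$.
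\end{proof}

\section{Proof of the Main Theorem}

\begin{thm}\label{main}
Let $(X,\Delta)$ be a projective klt pair with $X$ rationally connected. Then every extremal ray of $\NE(X)$ on which $K_X+\Delta\le0$ is a limit of rays spanned by rational curves. In particular, if $-(K_X+\Delta)$ is nef, then $\NE(X)=\RE(X)$.
\end{thm}

\begin{proof}
We may assume that $\dim X\ge2$. Let $z$ span such a ray, with $H\cdot z=1$, and suppose that $z\notin\RE(X)$. Take a projective resolution $\pi:Y\to X$. Since $Y$ is rationally connected, Proposition \ref{approx} provides $U$ and $c$. Take the curves $C_j$ of Proposition \ref{almostnef} for this $U$.

Let $a_j$ be the least positive integer with $\mu_{\min}(T_Y|_{C_j})>-a_j$. Then $a_j/d_j\to0$, and there are $r_j\in\RE(Y)$ with $\|r_j-[C_j]\|\le ca_j$. It follows that
\[ z=\lim\frac{\pi_*[C_j]}{d_j}=\lim\frac{\pi_*r_j}{d_j}\in\RE(X), \]
a contradiction. So $z\in\RE(X)$.

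Let $\Sigma$ be the closure of the set of classes $[R]/(H\cdot R)$ of rational curves. It is compact, so its convex hull is compact and equals $\{r\in\RE(X)\mid H\cdot r=1\}$. The class $z$ is an extreme point of this hull, so $z\in\Sigma$. The last assertion holds because $\NE(X)$ is the convex hull of its extremal rays.
\end{proof}

\begin{rem}\label{short}
If $X$ is smooth of dimension $n$, every rational curve is numerically equivalent to a sum of rational curves $R$ with $-K_X\cdot R\le n+1$ (\cite{Mori79}, Theorem 4). So these curves already span $\RE(X)$, and the approximating curves in Theorem \ref{main} can be chosen among them.
\end{rem}

\begin{cor}\label{adjoint}
Let $(X,\Delta)$ be as in Theorem \ref{main}, and let $D$ be a rationally ample $\mathbb{R}$-Cartier divisor.
\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{enumerate}
\item If $-(K_X+\Delta)$ is nef, then $D$ is ample.
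\item If $D$ is nef, then $K_X+\Delta+tD$ is ample for $t\gg0$.
\end{enumerate}
\end{cor}

\begin{proof}
Statement (i) follows from Theorems \ref{Kleiman} and \ref{main}. For (ii), consider the face $D^\perp\cap\NE(X)$. Its extremal rays are extremal in $\NE(X)$, and none lies in $\RE(X)$. By Theorem \ref{main}, $K_X+\Delta$ is positive on each of them, hence on all nonzero classes of the face.

On the compact slice $\{y\in\NE(X)\mid H\cdot y=1\}$, the function $D$ is thus nonnegative, and $K_X+\Delta$ is positive where $D$ vanishes. So $K_X+\Delta+tD$ is positive on the slice for $t\gg0$.
\end{proof}

\begin{cor}\label{Fano}
Let $X$ be a projective klt variety of dimension $n$ with nef $-K_X$. The following are equivalent.
\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{enumerate}
\item $X$ is $\mathbb{Q}$-Fano.
\item $X$ is rationally connected and $-K_X$ is rationally ample.
\end{enumerate}
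If $X$ is smooth, they are also equivalent to the following.
\begin{enumerate}
\setcounter{enumi}{2}
\item $X$ is rationally connected, it has no rational curve with $K_X\cdot R=0$, and its rational curves with $-K_X\cdot R\le n+1$ lie in finitely many numerical classes.
\end{enumerate}
\end{cor}

\begin{proof}
A $\mathbb{Q}$-Fano variety is rationally connected \cite{Zhang}, so (i) implies (ii) and (iii). Condition (iii) implies (ii) by Remark \ref{short}, and (ii) implies (i) by Corollary \ref{adjoint}.
\end{proof}

\begin{rem}\label{sharp}
Standard surfaces show that the form of Theorem \ref{main} cannot be improved.

(i) Limits are necessary. Blow up nine very general points of $\PP^2$. Then $-K_X$ is nef and spans a $K_X$-trivial extremal ray, and the only $K_X$-trivial curve is elliptic. In particular, positivity on every rational curve is not enough in Corollary \ref{Fano} (ii). Next let $E$ be the elliptic curve with an automorphism of order three, and let $X=(E\times E)/\mu_3$ for the diagonal action. This is a rational klt surface with $K_X\equiv0$ and round cone $\NE(X)\subset\mathbb{R}^4$. Uncountably many of its extremal rays contain no curve.

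(ii) The theorem fails for log canonical pairs and for $K$-positive rays. Blow up ten points on a smooth plane cubic, and let $E$ be its strict transform. Then $E^2=-1$, so $E$ spans an extremal ray. This ray is not in $\RE(X)$, because $E\cdot R\ge0$ for every rational curve $R$. Here $K_X+E\sim0$ and $K_X\cdot E=1$. For $t\gg0$, the divisor $H+tE$ is rationally ample but not nef.

(iii) Uniruledness is not enough, as the product of $\PP^1$ and an elliptic curve shows.
\end{rem}

In the last example the obstruction comes from the elliptic base. Proposition \ref{almostnef} also shows that a base of general type causes no such obstruction.

\begin{thm}\label{MRC}
Let $(X,\Delta)$ be a projective klt pair. Suppose that a dense open subset of $X$ has a proper surjective morphism, with rationally connected general fiber, onto an open subset of a smooth projective variety $Z$ of general type. Then the conclusions of Theorem \ref{main} and Corollary \ref{adjoint} hold for $(X,\Delta)$.
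\end{thm}

\begin{proof}
We may assume that $\dim X\ge2$ and $e=\dim Z\ge1$. It suffices to show that $z\in\RE(X)$ whenever $z$ spans an extremal ray and $(K_X+\Delta)\cdot z\le0$. Suppose not. Choose a projective resolution $\pi:Y\to X$ on which the map to $Z$ is a morphism $f$. Take $C_j$ as in Proposition \ref{almostnef}, with $U$ the smooth locus of $f$.

The image of $T_Y|_{C_j}\to f^*T_Z|_{C_j}$ has rank $e$, so $-f^*K_Z\cdot C_j\ge e\,\mu_{\min}(T_Y|_{C_j})$. Hence
\[ \limsup\, (f^*K_Z\cdot C_j)/d_j\le0. \]

Let $\iota:F\to X$ be a general fiber, and let $M$ be a $\mathbb{Q}$-Cartier divisor on $X$ which is ample on $F$. Then $M$ is ample on all general fibers, so $\pi^*M$ is $f$-big. As $K_Z$ is big, $\pi^*M+tf^*K_Z$ is big for some $t>0$. It is therefore nonnegative on the moving curves $C_j$, and in the limit we get $M\cdot z\ge0$. The cone $\iota_*\NE(F)$ is closed, because $H|_F$ is ample. By duality, $z\in\iota_*\NE(F)$.

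Write a preimage of $z$ as a sum of extremal classes of $\NE(F)$. Since $z$ is extremal, each summand maps to a positive multiple of $z$. The pair $(F,\Delta|_F)$ is klt, $F$ is rationally connected, and $K_F+\Delta|_F=(K_X+\Delta)|_F$. By Theorem \ref{main}, each summand lies in $\RE(F)$. So $z\in\RE(X)$, a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BM}
F. Bogomolov, M. McQuillan, Rational curves on foliated varieties, Foliation Theory in Algebraic Geometry, Simons Symposia, Springer (2016), 21-51.
\bibitem{CP}
F. Campana, Th. Peternell, Projective manifolds whose tangent bundles are numerically effective, Math. Ann. 289 (1991), 169-187.
\bibitem{DM}
P. Deligne, D. Mumford, The irreducibility of the space of curves of given genus, Publ. Math. IH\'ES 36 (1969), 75-109.
\bibitem{Flenner}
H. Flenner, Restrictions of semistable bundles on projective varieties, Comment. Math. Helv. 59 (1984), 635-650.
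\bibitem{GHS}
T. Graber, J. Harris, J. Starr, Families of rationally connected varieties, J. Amer. Math. Soc. 16 (2003), 57-67.
\bibitem{Ha70}
R. Hartshorne, Ample subvarieties of algebraic varieties, Lect. Notes Math. 156, Springer (1970).
\bibitem{Ha71}
R. Hartshorne, Ample vector bundles on curves, Nagoya Math. J. 43 (1971), 73-89.
\bibitem{JLR}
E. Jovinelly, B. Lehmann, E. Riedl, Free curves and fundamental groups, preprint (2025).
\bibitem{Kleiman}
S. Kleiman, Toward a numerical theory of ampleness, Ann. of Math. 84 (1966), 293-344.
\bibitem{Kollar}
J. Koll\'ar, Rational curves on algebraic varieties, Ergeb. Math. Grenzgeb. 32, Springer (1996).
\bibitem{KM}
J. Koll\'ar, S. Mori, Birational geometry of algebraic varieties, Cambridge Tracts in Math. 134 (1998).
\bibitem{Kovacs}
S. Kov\'acs, The cone of curves of a K3 surface, Math. Ann. 300 (1994), 681-691.
\bibitem{Laz}
R. Lazarsfeld, Positivity in algebraic geometry I, Ergeb. Math. Grenzgeb. 48, Springer (2004).
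\bibitem{LX}
B. Lehmann, J. Xiao, Convexity and Zariski decomposition structure, Geom. Funct. Anal. 26 (2016), 1135-1189.
\bibitem{LOY}
D. Li, W. Ou, X. Yang, On projective varieties with strictly nef tangent bundles, J. Math. Pures Appl. 128 (2019), 140-151.
\bibitem{Liu}
H. Liu, On a numerical criterion for Fano fourfolds, arXiv:2112.12412.
\bibitem{Miyaoka}
Y. Miyaoka, Deformations of a morphism along a foliation and applications, Proc. Symp. Pure Math. 46, Part 1 (1987), 245-268.
\bibitem{Mori79}
S. Mori, Projective manifolds with ample tangent bundles, Ann. of Math. 110 (1979), 593-606.
\bibitem{Mori82}
S. Mori, Threefolds whose canonical bundles are not numerically effective, Ann. of Math. 116 (1982), 133-176.
\bibitem{OpenAI}
OpenAI, Numerical semiampleness of nef adjoint divisors, preprint (2026), github.com/openai/math.
\bibitem{Serrano}
F. Serrano, Strictly nef divisors and Fano threefolds, J. reine angew. Math. 464 (1995), 187-206.
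\bibitem{SB}
N. I. Shepherd-Barron, Miyaoka's theorems on the generic seminegativity of $T_X$ and on the Kodaira dimension of minimal regular threefolds, Ast\'erisque 211 (1992), 103-114.
\bibitem{TZ}
Z. Tian, H. R. Zong, One-cycles on rationally connected varieties, Compos. Math. 150 (2014), 396-408.
\bibitem{Totaro}
B. Totaro, The cone conjecture for Calabi--Yau pairs in dimension 2, Duke Math. J. 154 (2010), 241-263.
\bibitem{Uehara}
H. Uehara, On the canonical threefolds with strictly nef anticanonical divisors, J. reine angew. Math. 522 (2000), 81-91.
\bibitem{Zhang}
Q. Zhang, Rational connectedness of log $\mathbb{Q}$-Fano varieties, J. reine angew. Math. 590 (2006), 131-142.
\end{thebibliography}
\end{document}
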